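\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\wh}{\widehat}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dens}{\operatorname{dens}}

\title{A polylogarithmic lower bound for Littlewood's problem\\ on the zeros of cosine polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{Littlewood's problem on the zeros of cosine polynomials}, one is given
a set $A$ of $N$ nonnegative integers, and asks how few zeros the function
$\sum_{t\in A}\cos(t\theta)$ can have in a period.

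The best previous lower bound that we know of is $(\log\log N)^{1-o(1)}$, due to
Bedert. The best known constructions have $O((N\log N)^{2/3})$ zeros.

We improve the lower bound exponentially: every such function changes sign
$\Omega((\log N)^{2/3}/(\log\log N)^2)$ times. More generally, if each frequency
may be repeated up to $H$ times and there are $d$ sign changes, then
$H^2(d+1)^{3/2}\ge(\log N)^{1-o(1)}$. By a construction of Belov and Konyagin,
this tradeoff is optimal up to the exponents.

The proof adapts the use of Littlewood polynomials and Mahler measure in
mean-based trace reconstruction. We show that if there are few sign changes,
then the coefficient sequence is exactly periodic on most dyadic intervals, and
that this periodicity in turn forces sign changes near $\theta=0$.
\end{abstract}

\section{Introduction}

Let $A$ be a set of $N$ nonnegative integers and let
$f_A(\theta)=\sum_{t\in A}\cos(t\theta)$. Write $Z(N)$ for the least possible
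number of zeros of $f_A$ in $[0,2\pi)$. The elements of $A$ may be arbitrarily
large; only their number is fixed. In his 1968 collection,
Littlewood~\cite[Problem~22]{Lit68} asked for a lower bound on $Z(N)$, and
suggested that the answer might be close to $N$. That guess turned out to be
wrong, and it took almost fifty years to prove even that $Z(N)$ tends to
infinity.

Any lower bound has to use the arithmetic of the coefficients. The Fej\'er
kernel is a cosine polynomial with arbitrarily many positive coefficients, and
it never changes sign.

\subsection{Prior work}

Borwein, Erd\'elyi, Ferguson and Lockhart~\cite{BEFL08} showed that
$Z(N)=O(N^{5/6}\log N)$. Ju\v{s}kevi\v{c}ius and Sahasrabudhe~\cite{JS21} and,
independently, Konyagin~\cite{Kon20} improved this to $O((N\log N)^{2/3})$.

In the other direction, Borwein and Erd\'elyi~\cite{BE07} proved that the number
of zeros tends to infinity along the initial segments of any fixed infinite set.
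Erd\'elyi~\cite{Erd16} and Sahasrabudhe~\cite{Sah19} independently proved that
$Z(N)\to\infty$. Sahasrabudhe obtained the rate $(\log\log\log N)^{1/2-o(1)}$,
and Erd\'elyi~\cite{Erd20} raised its exponent to $1-o(1)$. The work closest to
ours is that of Bedert~\cite{Bed24}, who proved
$Z(N)\ge(\log\log N)^{1-o(1)}$. Several of these results also apply to
coefficients from an arbitrary fixed finite set, whereas ours needs nonnegative
coefficients.

The picture changes if frequencies may be repeated. For every $n\ge2$, Belov and
Konyagin~\cite{BK96} constructed a \emph{nonnegative} cosine polynomial
$\sum_{t\ge0}c_t\cos(t\theta)$ whose coefficients are nonnegative integers, with
$\sum_{t\ge1}c_t=n$ and $c_0=O(\log^3n)$. Nonnegativity implies $c_t\le2c_0$, so
all of its coefficients are $O(\log^3 n)$.

\subsection{Our results}

\begin{theorem}[Littlewood's problem]\label{thm:main}
There is a universal constant $c>0$ such that, for all sufficiently large $N$,
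\[
 Z(N)\ \ge\ c\,\frac{(\log N)^{2/3}}{(\log\log N)^2}.
\]
The same bound holds for the number of sign changes of $f_A$.
\end{theorem}

Theorem~\ref{thm:main} is the case $H=1$ of the following statement.

\begin{theorem}[Bounded multiplicities]\label{thm:general}
Let $f(\theta)=\sum_{t=0}^{n}c_t\cos(t\theta)$ with $c_t\in\{0,1,\dots,H\}$, and
suppose that $f$ has $d$ sign changes in a period. If $N=f(0)$ exceeds a
universal constant, then
\[
 \log N=O\Bigl(H^2(d+1)^{3/2}(\log\log N)^3+H^2(d+1)(\log\log N)^4\Bigr).
\]
\end{theorem}

So $\max(H,d)\ge(\log N)^{2/7-o(1)}$ always holds, while the Belov--Konyagin
polynomials have $\max(H,d)=O(\log^3N)$. The smallest possible value of
$\max(H,d)$ among polynomials with $f(0)\ge N$ is therefore
$(\log N)^{\Theta(1)}$. For $H=1$ we do not determine the order of $Z(N)$: a
large gap remains between Theorem~\ref{thm:main} and the known constructions.

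We also record a consequence for algebraic polynomials.

\begin{corollary}
A self-reciprocal polynomial $P$ with coefficients in $\{0,1\}$ and $N$ nonzero
terms has $\Omega((\log N)^{2/3}/(\log\log N)^2)$ distinct zeros on the unit
circle.
\end{corollary}
\begin{proof}
If $P(z)=z^nP(1/z)$, then $e^{-in\theta}P(e^{2i\theta})$ is a cosine polynomial
with coefficients in $\{0,1,2\}$ and value $N$ at $0$. It has twice as many
zeros in a period as $P$ has on the circle. Apply Theorem~\ref{thm:general} with
$H=2$.
\end{proof}

\subsection{Our techniques}

For this overview we take $H=1$ and ignore factors of $\log\log N$.

De, O'Donnell and Servedio~\cite{DOS17} analyzed mean-based trace reconstruction
by encoding a sequence as a polynomial and studying its size on parts of a
circle; Nazarov and Peres~\cite{NP17} independently did the same. The analysis
in~\cite{DOS17} rests on two complementary facts, which go back
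to~\cite{BE97,BEK99}. A \emph{Littlewood polynomial}, meaning one with
coefficients in $\{-1,0,1\}$, can be made very small on a prescribed small set.
But it cannot be small on too much of the circle, because the geometric mean of
its modulus is at least $1$. We use both facts.

From earlier work on Littlewood's problem~\cite{BE07,Sah19,Erd20,Bed24} we take
the following scheme. One multiplies $f$ by a polynomial, uses the scarcity of
sign changes to bound the $L^1$ norm of the product, and applies the solution of
Littlewood's $L^1$ conjecture to conclude that the coefficients of $f$ are
piecewise periodic. The period obtained can be exponential in the number $d$ of
sign changes, and a loss polynomial in the period leads to a bound no better
than $\log\log N$. Our argument loses only the \emph{logarithm} of the period.
It has three steps.

First, we multiply $f$ by a Littlewood polynomial of degree about $d$ that is
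small at the sign changes. The product has only $e^{O(d)}$ nonzero coefficients,
and we call their positions \emph{breaks}. Between breaks, the coefficients of
$f$ are periodic.

Second, we show that the breaks lie in only about $d^{3/2}$ dyadic intervals.
Each dyadic interval with a break yields a nonzero polynomial with integer
coefficients, which the geometric mean bound prevents from being small. On the
other hand, $f$ has $L^1$ norm about $\sqrt d$ away from its sign changes, and a
Calder\'on--Zygmund decomposition limits how many such polynomials can come from
it. This step is in the spirit of Paley's inequality for lacunary coefficients.

Third, we look near $\theta=0$. Outside $e^{O(d)}$ gaps, the set $A$ has density
at least about $1/d$. So at most scales $\ell$ its density changes abruptly
somewhere, and this forces $|f|$ to have substantial mass on
$|\theta|\approx1/\ell$. If the coefficients are periodic for $t\approx\ell$,
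then $f$ has almost zero mean on that range of $\theta$, so it must change sign
there. There are about $\log N$ scales, and hence $\log N\lesssim d^{3/2}$.

\section{Preliminaries and terminology}

Integrals, $L^p$ norms, Fourier coefficients and convolutions on
$\T=\R/2\pi\Z$ are taken with respect to the uniform probability measure $\mu$.
We write $|I|$ for the length of an arc $I$, and $3I$ for the concentric arc of
three times the length. We identify a Laurent polynomial $P(z)$ with the
function $P(e^{i\theta})$.

Fix $f$ as in Theorem~\ref{thm:general}. Put $a_t=c_{|t|}$ for $t\ne0$ and
$a_0=2c_0$, with $a_t=0$ for $|t|>n$. Then
\[
 F(\theta):=2f(\theta)=\sum_{t\in\Z}a_te^{it\theta},\qquad a_t\in\{0,1,\dots,2H\}.
\]
Let $\Theta\subset\T$ be the set of the $d$ sign changes. Let $\sigma$ be the
$\pm1$-valued function that is constant on each arc of $\T\setminus\Theta$ and
satisfies $\sigma F=|F|$. We use the abbreviations
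\[
 L=\ln N,\qquad \lambda=\ln L,\qquad s=d+1,\qquad D=\lceil20s\lambda\rceil .
\]
We prove Theorem~\ref{thm:general} by contradiction. From now on we assume that
$N$ is sufficiently large and that
\begin{equation}\label{eq:assume}
 H^2\bigl(s^{3/2}\lambda^3+s\lambda^4\bigr)\le\epsilon L,
\end{equation}
where $0<\epsilon<1$ is a small universal constant chosen in
Section~\ref{sec:reduction}. In particular $HD=o(L)$. All constants implied by
$O(\cdot)$ are universal and independent of $\epsilon$, and all $o(1)$ terms are
uniform in $f$.

At most $N$ positive integers $t$ have $a_t\ne0$, so
\begin{equation}\label{eq:harmonic}
 \sum_{t\ne0}a_t/|t|\le2H(1+L).
\end{equation}
Hence $F$ has a primitive on $[-\pi,\pi]$ that is bounded by $2\pi H+2H(1+L)$.
Splitting $[-\pi,\pi]$ into at most $s$ intervals on which $F$ has constant
sign gives
\begin{equation}\label{eq:crude}
 \|F\|_1\le HsL\le L^2 .
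\end{equation}

We need the solution of Littlewood's $L^1$ conjecture, which was found
independently by Konyagin~\cite{Kon81} and by McGehee, Pigno and Smith. We use
it in the following form.

\begin{theorem}[\cite{MPS81}]\label{thm:MPS}
If a Laurent polynomial $P$ has $K\ge1$ nonzero coefficients, each of modulus at
least $1$, then $\ln K=O(\|P\|_1)$.
\end{theorem}

We also need the standard lower bound on Mahler measure. It follows from
Jensen's formula, since the lowest nonzero coefficient has modulus at least $1$.

\begin{fact}\label{fact:mahler}
Every nonzero Laurent polynomial $P$ with integer coefficients satisfies
$\int\ln|P|\ge0$.
\end{fact}

Finally, for an integer $w\ge1$ let $v_w$ be the de la Vall\'ee Poussin kernel.
Its Fourier coefficients $\wh v_w(t)$ equal $1$ for $|t|\le w$, equal $0$ for
$|t|\ge2w$, and are linear in between. It is twice one Fej\'er kernel minus
another, which gives (see~\cite{Kat04})
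\begin{equation}\label{eq:vp}
 \|v_w\|_1\le3,\qquad \int_{x\le|\theta|\le\pi}|v_w|=O\Bigl(\frac1{wx}\Bigr)
 \quad(x>0).
\end{equation}

\section{Breaks}

\subsection{A Littlewood polynomial that is small at the sign changes}

\begin{lemma}\label{lem:U}
There is a polynomial $U(z)=\sum_{0\le j<D}u_jz^j$ with $u_j\in\{-1,0,1\}$ and
$u_0\ne0$ such that $|U(e^{i\theta})|\le1/L$ for all $\theta\in\Theta$.
\end{lemma}
\begin{proof}
Consider the $2^D$ polynomials of degree less than $D$ with coefficients in
$\{0,1\}$. Their values on the unit circle lie in a square of side $2D$. Cut
this square into $\lceil4DL\rceil^2\le L^8$ squares of side at most $1/(2L)$.
Since $2^D>L^{8d}$, two of the polynomials land in the same small square at
every point of $\Theta$. Take their difference, and divide it by the largest
possible power of $z$.
\end{proof}

\begin{definition}
Let $b_t=\sum_ju_ja_{t-j}$ be the $t$th coefficient of $UF$. An integer $t$ is a
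\emph{break} if $b_t\ne0$.
\end{definition}

\subsection{The number of breaks}

\begin{proposition}\label{prop:few}
There is a universal constant $C_1\ge2$ such that the number of breaks is at
most $e^\kappa$, where $\kappa=C_1HD$.
\end{proposition}
\begin{proof}
The $b_t$ are integers, so by Theorem~\ref{thm:MPS} it suffices to show that
$\|UF\|_1=O(HD)$. Let $\varphi=\sigma|U|$. Then
\[
 \|UF\|_1=\int F\varphi=\sum_ta_t\,\wh\varphi(-t).
\]
The function $\varphi$ is Lipschitz on each arc of $\T\setminus\Theta$, and its
jumps have size at most $2/L$. Let $\varphi'$ be its derivative on these arcs.
By Parseval's identity, $\|\varphi\|_2\le D^{1/2}$ and
$\|\varphi'\|_2\le\|\frac{d}{d\theta}U\|_2\le D^{3/2}$.

By Cauchy--Schwarz, the terms with $|t|\le D$ contribute at most
$2H\sqrt{2D+1}\,\|\varphi\|_2=O(HD)$. For the remaining terms, integration by
parts gives
\[
 |\wh\varphi(t)|\le\frac{|\wh{\varphi'}(t)|}{|t|}+\frac{d}{\pi L|t|}.
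\]
By Cauchy--Schwarz, the first part contributes at most
$2H\sqrt{2/D}\,\|\varphi'\|_2=O(HD)$. By~\eqref{eq:harmonic}, the second part
contributes $O(Hd)$.
\end{proof}

Note that $\kappa=O(Hs\lambda)$, and that $e^\kappa=N^{o(1)}$
by~\eqref{eq:assume}.

\begin{proposition}\label{prop:periodic}
Let $[x,y]$ be an interval of at least $e^\kappa$ integers that contains no
break. Then the restriction of $(a_t)$ to $[x,y]$ has a period $q\le e^\kappa$.
\end{proposition}
\begin{proof}
Let $r=\deg U$. If $r=0$ then $a_t=0$ on the interval. Otherwise consider the
windows $W_t=(a_{t-r+1},\dots,a_t)$ for $x-1\le t\le y$. Since $u_0$ and $u_r$
are nonzero, the equation $b_t=0$ determines each of $W_{t-1}$ and $W_t$ from
the other, by a rule that does not depend on $t$. There are at most
$(2H+1)^r\le e^\kappa$ possible windows, so $W_t=W_{t+q}$ for some $t$ and some
$1\le q\le e^\kappa$. This equality propagates in both directions.
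\end{proof}

\subsection{Reduction to counting scales}\label{sec:reduction}

Put
\[
 M=\lceil L^8\rceil,\qquad J=\Bigl\lfloor\frac{L}{2\ln M}\Bigr\rfloor,\qquad
 B_j=\bigl\{\theta: M^{-j-1/2}\le|\theta|\le M^{-j+1/2}\bigr\}.
\]
Thus $M^J\le\sqrt N<M^{J+1}$ and $L/(20\lambda)\le J\le L$. The bulk of the
paper is devoted to the next two theorems.

\begin{theorem}[Few scales contain a break]\label{thm:scales}
The number of integers $j$ such that $2^j\ge N^{1/4}$ and $[2^j,2^{j+1})$
contains a break is $O\bigl(H^2(s^{3/2}\lambda^2+s\lambda^3)\bigr)$.
\end{theorem}

\begin{theorem}[Most scales carry mass]\label{thm:mass}
For all but at most $3\kappa$ of the integers $j\in[1,J-1]$, we have
$\int_{B_j}|F|\ge1/(64L)$.
\end{theorem}

They are brought into conflict by the following lemma.

\begin{lemma}\label{lem:quiet}
Suppose that $M^{j-2}\ge N^{1/3}$, that there is no break in
$[M^{j-2},M^{j+2}]$, and that $F$ has no sign change in
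$[\frac12M^{-j-1/2},\,2M^{-j+1/2}]$. Then $\int_{B_j}|F|=O(HM^{-3/2})$.
\end{lemma}
\begin{proof}
Write $\eta_1=M^{-j-1/2}$ and $\eta_2=M^{-j+1/2}$. By
Proposition~\ref{prop:periodic}, the sequence $(a_t)$ has a period
$q\le e^\kappa$ on $[M^{j-2},M^{j+2}]$. Let $\rho\in[0,2H]$ be its mean over one
period. For $\eta\in[\eta_1/2,2\eta_2]$ consider the tent function
$\Delta_\eta(\theta)=\max(0,1-|\theta|/\eta)$. Its Fourier coefficients are
\[
 \wh\Delta_\eta(t)=\frac{\eta}{2\pi}\Bigl(\frac{\sin(t\eta/2)}{t\eta/2}\Bigr)^2,
\]
and they sum to $\Delta_\eta(0)=1$. Therefore
\[
 \int F\Delta_\eta-\rho=\sum_t(a_t-\rho)\wh\Delta_\eta(t).
\]
The terms with $|t|<M^{j-2}$ contribute $O(H\eta M^{j-2})$, and those with
$|t|>M^{j+2}$ contribute $O(H/(\eta M^{j+2}))$. On each of the two remaining
intervals, the partial sums of $a_t-\rho$ are at most $2Hq$ in modulus. The
sequence $\wh\Delta_\eta$ has maximum and total variation $O(\eta)$, so
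summation by parts bounds these terms by $O(Hq\eta)$. Since $q\le M^{j-2}$, we
conclude that
\begin{equation}\label{eq:tent}
 \int F\Delta_\eta=\rho+O(HM^{-3/2}).
\end{equation}

Now let
\[
 \Psi=(2\Delta_{2\eta_2}-\Delta_{\eta_2})-(2\Delta_{\eta_1}-\Delta_{\eta_1/2}).
\]
This function is nonnegative, equals $1$ on $B_j$, and is supported on
$\eta_1/2\le|\theta|\le2\eta_2$. Since $F$ is even, it has constant sign on that
set. Hence $\int_{B_j}|F|\le|\int F\Psi|$. When we expand the last integral
using~\eqref{eq:tent}, the terms $\rho$ cancel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Consider the integers $j$ with $3J/4\le j\le J-1$. There are at least
$J/5\ge L/(100\lambda)$ of them, and each satisfies $M^{j-2}\ge N^{1/3}$. We
discard $j$ for any of three reasons.
\begin{itemize}
\item It is one of the at most $3\kappa$ exceptions in Theorem~\ref{thm:mass}.
\item There is a sign change in $[\frac12M^{-j-1/2},2M^{-j+1/2}]$. Each sign
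change is responsible for at most two values of $j$.
\item There is a break in $[M^{j-2},M^{j+2}]$. Such a break lies in one of the
dyadic intervals counted by Theorem~\ref{thm:scales}, and each of these is
responsible for at most five values of $j$.
\end{itemize}
The number of discarded values is
$O(H^2(s^{3/2}\lambda^2+s\lambda^3))$, which is $O(\epsilon L/\lambda)$
by~\eqref{eq:assume}. So if $\epsilon$ is a small enough constant, some $j$
remains. For that $j$, Theorem~\ref{thm:mass} and Lemma~\ref{lem:quiet} give
\[
 \frac1{64L}\le\int_{B_j}|F|=O(HM^{-3/2})=O(L^{-11}).
\]
This is false for large $N$, so~\eqref{eq:assume} cannot hold.
\end{proof}

\section{Proof of Theorem~\ref{thm:scales}}

\subsection{The size of $F$ away from its sign changes}

Let $\delta=L^{-2}$. Let $g(\theta)$ equal $F(\theta)$ if
$\dist(\theta,\Theta)\ge\delta$, and equal $0$ otherwise. (If $\Theta$ is empty,
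the distance is infinite.) The function $g$ satisfies a much better bound
than~\eqref{eq:crude}. The proof follows that of Bernstein's theorem on
absolutely convergent Fourier series~\cite{Kat04}.

\begin{lemma}\label{lem:far}
We have $\|g\|_1\le m$, where $m=C_2H\sqrt s\,\lambda$ and $C_2\ge1$ is a
universal constant.
\end{lemma}
\begin{proof}
Let $\varphi=\sigma\cdot\min(1,\dist(\cdot,\Theta)/\delta)$. Then
\[
 \|g\|_1\le\int F\varphi\le2H\sum_t|\wh\varphi(t)|.
\]
The function $\varphi$ is bounded by $1$, is $(1/\delta)$-Lipschitz, and has
total variation at most $2d$. So for $h>0$,
\[
 \|\varphi(\cdot+h)-\varphi\|_2^2
 \le\|\varphi(\cdot+h)-\varphi\|_\infty\,\|\varphi(\cdot+h)-\varphi\|_1
 \le\min(2,h/\delta)\cdot dh.
\]
Let $T\ge1$ be a power of $2$ and take $h=1/T$. For $T\le|t|<2T$ we have
$|e^{ith}-1|\ge2\sin(1/2)$. Parseval's identity and Cauchy--Schwarz therefore
give
\[
 \sum_{T\le|t|<2T}|\wh\varphi(t)|
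 =O\Bigl(\sqrt d\cdot\min\bigl(1,(T\delta)^{-1/2}\bigr)\Bigr).
\]
Summing over $T$ and adding $|\wh\varphi(0)|\le1$ gives
$\sum_t|\wh\varphi(t)|=O(\sqrt s\,\ln(1/\delta))$.
\end{proof}

\subsection{Each scale with a break yields an integer polynomial}

Let $\mathcal S$ be the set of integers $j$ counted in
Theorem~\ref{thm:scales}. We first find an isolated group of breaks at each of
these scales.

\begin{lemma}\label{lem:isolate}
For each $j\in\mathcal S$ there are a break $t_j$ and an integer
$w_j\ge2^{j-5}e^{-7\kappa}$ such that
$[t_j-2w_j,t_j+2w_j]\subset(2^{j-1},2^{j+2})$ and no break $x$ satisfies
$w_j/2\le|x-t_j|\le3w_j$.
\end{lemma}
\begin{proof}
We maintain an interval $[t-r,t+r]$ centered at a break $t$. Initially $t$ is a
break in $[2^j,2^{j+1})$ and $r=2^{j-2}$. We stop as soon as no break $x$ has
$r/32\le|x-t|\le r/2$. If there is such an $x$, the intervals of radius $r/100$
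about $t$ and $x$ are disjoint and lie inside the current interval, and we pass
to the one with fewer breaks.

Each step at least halves the number of breaks in the interval, and that number
stays positive. So we stop after at most $\kappa/\ln2$ steps, with
$r\ge2^{j-2}e^{-7\kappa}=2^jN^{-o(1)}$. Take $t_j=t$ and $w_j=\lceil r/8\rceil$.
Then $w_j/2\ge r/32$ and $3w_j\le r/2$, as $r$ is large.
\end{proof}

In particular $w_j\ge N^{1/5}$. Define the kernel
$k_j(\theta)=e^{it_j\theta}v_{w_j}(\theta)$. The next lemma shows that $F*k_j$
is bounded below on average, even after a small set is removed. Its last step is
the geometric mean argument of~\cite[Section~5.1]{DOS17}, with an arbitrary set
in place of an arc.

\begin{lemma}\label{lem:block}
If $j\in\mathcal S$ and $\mu(\Omega)\le1/\lambda$, then
$\int_{\T\setminus\Omega}|F*k_j|\ge e^{-8}/2-o(1)$.
\end{lemma}
\begin{proof}
Write $t=t_j$, $w=w_j$ and $\psi=\wh k_j$, so that
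$F*k_j=\sum_x\psi(x)a_xz^x$. By Proposition~\ref{prop:periodic}, the sequence
$(a_x)$ is periodic on each of $[t-3w,t-w/2]$ and $[t+w/2,t+3w]$. Let
$q\le e^{2\kappa}=N^{o(1)}$ be the product of the two periods. Then $q\le w/2$,
and
\begin{equation}\label{eq:margin}
 a_x=a_{x-q}\qquad\text{whenever }w<|x-t|<2w.
\end{equation}
Since $\psi(x)=1$ for $|x-t|\le w$, it follows that $(1-z^q)(F*k_j)=P+E$, where
\[
 P=\sum_{|x-t|\le w}(a_x-a_{x-q})z^x,\qquad
 E=\sum_x\bigl(\psi(x)-\psi(x-q)\bigr)a_{x-q}z^x .
\]
The polynomial $E$ has at most $5w$ nonzero coefficients, each at most $2Hq/w$
in modulus. So $\|E\|_1\le\|E\|_2=O(Hq/\sqrt w)=o(1)$.

The polynomial $P$ has integer coefficients, and we claim that it is nonzero.
Otherwise~\eqref{eq:margin} extends to all $|x-t|<2w$. As $D\le w$, this gives
$b_x=b_{x-q}$ for $|x-t|\le w$. Then all of $t,t+q,t+2q,\dots$ up to $t+w$ are
breaks. One of them lies in $[t+w/2,t+w]$, contrary to Lemma~\ref{lem:isolate}.

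By~\eqref{eq:crude} and~\eqref{eq:vp}, we have
$\|P\|_1\le6\|F\|_1+o(1)\le L^3$. Let $\beta=\mu(\Omega)$, which we may assume
is positive, and let $X=\int_{\T\setminus\Omega}|P|$. Apply
Fact~\ref{fact:mahler}, and then the concavity of the logarithm on $\Omega$ and
on its complement:
\[
 0\le\int\ln|P|\le\beta\ln\frac{L^3}{\beta}+(1-\beta)\ln\frac{X}{1-\beta}
 \le3+\ln2+(1-\beta)\ln X.
\]
Since $\beta\le1/2$, we get $X\ge e^{-8}$. The lemma follows because
$|P|\le2|F*k_j|+|E|$.
\end{proof}

\subsection{Summing over the scales}

\begin{proof}[Proof of Theorem~\ref{thm:scales}]
We apply the Calder\'on--Zygmund decomposition~\cite{Ste70} to $g$ at height
$\Lambda=6\lambda m$. Explicitly, let $\mathcal I$ be the family of maximal
dyadic arcs on which the average of $|g|$ exceeds $\Lambda$. Let $g_0$ equal $g$
outside these arcs, and equal the average of $g$ on each of them. For
$I\in\mathcal I$ let $g_I=(g-g_0)1_I$. Then $g=g_0+\sum_Ig_I$, each $g_I$ has
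mean zero, and $|g_0|\le2\Lambda$ almost everywhere. By Lemma~\ref{lem:far},
\[
 \sum_I\mu(I)\le\frac1{6\lambda},\qquad \|g_0\|_2^2\le2\Lambda m,\qquad
 \sum_I\|g_I\|_1\le2m.
\]
Let $\Omega$ be the union of the arcs $3I$ and of the $2\delta$-neighborhood of
$\Theta$. Then $\mu(\Omega)\le1/(2\lambda)+d\delta\le1/\lambda$.

The function $F-g$ is supported at distance at least $\delta$ from
$\T\setminus\Omega$. By~\eqref{eq:crude} and~\eqref{eq:vp},
\[
 \int_{\T\setminus\Omega}|(F-g)*k_j|=O\Bigl(\frac{L^2}{w_j\delta}\Bigr)=o(1).
\]
Lemma~\ref{lem:block} now gives, for every $j\in\mathcal S$,
\begin{equation}\label{eq:split}
 \frac{e^{-8}}3\le\int_{\T\setminus\Omega}|g*k_j|
 \le\|g_0*k_j\|_2+\sum_I\int_{\T\setminus3I}|g_I*k_j| .
\end{equation}
We sum this over $j\in\mathcal S$.

For the first term, $\wh k_j$ takes values in $[0,1]$ and is supported in
$(2^{j-1},2^{j+2})$. Each integer lies in at most three of these intervals. By
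Cauchy--Schwarz and Parseval's identity,
\[
 \sum_{j\in\mathcal S}\|g_0*k_j\|_2\le\sqrt{3|\mathcal S|}\;\|g_0\|_2
 \le6m\sqrt{\lambda|\mathcal S|}.
\]

For the second term, we bound $\int_{\T\setminus3I}|g_I*k_j|$ in three ways.
\begin{itemize}
\item It is at most $3\|g_I\|_1$, by the first part of~\eqref{eq:vp}.
\item It is $O(\|g_I\|_1/(w_j|I|))$, by the second part of~\eqref{eq:vp}.
\item It is at most $|I|\,\|k_j'\|_1\|g_I\|_1$, because $g_I$ has mean zero and
is supported on $I$. Bernstein's inequality in $L^1$ gives
$\|k_j'\|_1\le3\cdot2^{j+2}$.
\end{itemize}
Using $w_j\ge2^{j-5}e^{-7\kappa}$, we obtain
\[
 \sum_{j\in\mathcal S}\int_{\T\setminus3I}|g_I*k_j|
 \le O(\|g_I\|_1)\sum_{j\in\Z}
 \min\Bigl(2^j|I|,\ 1,\ \frac{e^{7\kappa}}{2^j|I|}\Bigr)
 =O(\kappa\|g_I\|_1).
\]

Substituting both estimates into~\eqref{eq:split} yields
$|\mathcal S|=O(m\sqrt{\lambda|\mathcal S|}+m\kappa)$. Hence
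\[
 |\mathcal S|=O(\lambda m^2+m\kappa)=O\bigl(H^2(s\lambda^3+s^{3/2}\lambda^2)\bigr).
 \qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:mass}}

In this section all intervals consist of integers, and the length of an interval
is its number of elements. The \emph{density} $\dens(I)$ of an interval $I$ is
the average of $a_t$ over $t\in I$. Put $\tau=1/(16D)$.

Cut the support of $(a_t)$ into \emph{clusters}, by cutting between consecutive
elements that differ by at least $D$. Call the first and last elements of each
cluster \emph{ends}. If $t$ is the first element of a cluster, then
$b_t=u_0a_t\ne0$, so $t$ is a break. There are therefore at most $e^\kappa$
clusters and at most $2e^\kappa$ ends.

The following observation is where we use that the coefficients are nonnegative.

\begin{lemma}\label{lem:ends}
Let $I$ be an interval of length at least $D$. If $(a_t)$ does not have $D$
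consecutive zeros in $I$, then $\dens(I)\ge8\tau$. If $0<\dens(I)<8\tau$, then
$I$ contains an end.
\end{lemma}
\begin{proof}
Let $\ell$ be the length of $I$. In the first case there are at least
$\lfloor\ell/D\rfloor\ge\ell/(2D)$ nonzero entries in $I$, each at least $1$. In
the second case $I$ contains both a nonzero entry and a run of $D$ zeros. The
position of a nonzero entry of $I$ nearest to that run is an end.
\end{proof}

\begin{definition}
An integer $j\ge1$ is an \emph{edge scale} if there are an interval $I$ of
length $M^j$ and an integer $h$ with $|h|\le2M^j$ such that
$|\dens(I+h)-\dens(I)|\ge\tau$.
\end{definition}

\begin{proposition}\label{prop:edges}
All but at most $3\kappa$ of the integers in $[1,J-1]$ are edge scales.
\end{proposition}
\begin{proof}
We will twice use the following \emph{sliding argument}. Shifting an interval of
length at least $M$ by one position changes its density by at most
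$2H/M\le\tau$. So if we slide such an interval from a position of density below
$2\tau$ to a position of density above $3\tau$, then at some point its density
lies in $[2\tau,3\tau]$.

For $1\le j\le J$ let
\[
 \alpha_j=2\tau-(J-j)\tau/L,\qquad \beta_j=3\tau+(J-j)\tau/L,
\]
so that $[2\tau,3\tau]\subseteq[\alpha_j,\beta_j]\subseteq[\tau,4\tau]$. We
construct nested intervals $I_J\supset\dots\supset I_1$, where $I_j$ has length
$M^j$ and density in $[\alpha_j,\beta_j]$.

The support of $(a_t)$ has at least $N/H$ elements, so some cluster has at least
$N/(He^\kappa)\ge\sqrt N\ge M^J$ elements. An interval of length $M^J$ lying
between the ends of this cluster has density at least $8\tau$, by
Lemma~\ref{lem:ends}. An interval far from the support has density $0$. The
sliding argument now provides $I_J$.

Given $I_j$ with $j\ge2$, cut it into $M$ \emph{cells} of length $M^{j-1}$. Call
a cell \emph{low} if its density is below $\alpha_{j-1}$, \emph{high} if its
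density is above $\beta_{j-1}$, and \emph{mixed} otherwise.

\medskip\noindent
\emph{Case I: at least two cells are mixed.} Let $I_{j-1}$ be a mixed cell that
contains at most half of the ends in $I_j$.

\medskip\noindent
\emph{Case II: at most one cell is mixed.} If no cell were low, we would have
\[
 \dens(I_j)\ge(1-1/M)\beta_{j-1}\ge\beta_{j-1}-4\tau/M>\beta_j .
\]
If no cell were high, we would have
$\dens(I_j)\le\alpha_{j-1}+4\tau/M<\alpha_j$. So both kinds of cell occur, and
some low cell and some high cell have at most one cell between them. Their
densities differ by at least $\tau$, so $j-1$ is an edge scale. Sliding from one
of them to the other provides $I_{j-1}\subset I_j$.

\medskip
By Lemma~\ref{lem:ends}, the last interval $I_1$ contains an end. Hence Case~I
occurs at most $\log_2(2e^\kappa)\le3\kappa$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
By Proposition~\ref{prop:edges}, it suffices to prove the bound when $j$ is an
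edge scale. Let $I$ and $h$ witness this, and write $\ell=M^j$. Then
\[
 \dens(I+h)-\dens(I)=\int F\,\overline{k},\qquad\text{where}\quad
 k(\theta)=(e^{ih\theta}-1)\cdot\frac1\ell\sum_{t\in I}e^{it\theta}.
\]
For $0<|\theta|\le\pi$ we have
\[
 |k(\theta)|\le\min\Bigl(2\ell|\theta|,\ 2,\ \frac{2\pi}{\ell|\theta|}\Bigr).
\]
In particular $|k|\le2\pi/\sqrt M$ outside $B_j$. Using~\eqref{eq:crude}, we get
\[
 \tau\le2\int_{B_j}|F|+\frac{2\pi}{\sqrt M}\|F\|_1\le2\int_{B_j}|F|+\frac{2\pi}{L^2}.
\]
Since $D\le L$, we have $\tau\ge1/(16L)$, and the last term is at most $\tau/2$.
Therefore $\int_{B_j}|F|\ge\tau/4\ge1/(64L)$.
\end{proof}

\section{Conclusions}

The main question left open is whether $Z(N)\ge N^{c}$ for some $c>0$. The
Belov--Konyagin polynomials show that a proof cannot tolerate multiplicities
that are polylogarithmic in $N$, as ours does up to a smaller power of the
logarithm. It would have to make stronger use of the coefficients being $0$
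or $1$.

A more modest goal is to raise the exponent $2/3$ to $1$. The only loss of a
power of $d$ in our argument is the term $m\kappa$ in the proof of
Theorem~\ref{thm:scales}. It arises because an isolated group of breaks may be
$e^{\Theta(\kappa)}$ times narrower than its distance from the origin. We do not
know how to avoid this. It would also be interesting to extend
Theorem~\ref{thm:general} to coefficients of both signs, for which
Lemma~\ref{lem:ends} fails.

\end{document}
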